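\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\GC}{\Gamma_{\mathrm C}}
\newcommand{\GD}{\Gamma_{\mathrm D}}
\newcommand{\G}{\mathsf G}
\newcommand{\Gh}{\widehat{\mathsf G}}
\newcommand{\Ball}{\mathcal B}
\newcommand{\En}{\mathcal E}
\newcommand{\Rig}{\mathcal R}
\newcommand{\sig}{\mathsf s}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator*{\mean}{mean}

\title{Non-existence for the Signorini problem with Coulomb friction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the static Signorini problem with Coulomb friction in three-dimensional linear elasticity need not have a weak solution. For every constant friction coefficient $f>0$, we construct a bounded, uniformly positive elasticity tensor and a flat, open contact boundary for which an open set of data admits no solution. For small $f$, the material is isotropic. Boundary element approximations of these problems exist and are bounded, but no subsequence of them converges in the energy norm.
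\end{abstract}

\section{Introduction}
Nitsche's method has become a standard tool for unilateral contact since the work of Chouly and Hild \cite{CH}. Burman, Frei and Scroggs \cite{BFS} carried it over to boundary elements for the scalar Signorini problem, and proposed elasticity and friction as the next steps. With Coulomb friction, discrete solutions are known to exist, see for example \cite{CHLR}. A convergence theory also needs a solution of the continuous problem. Whether there always is one is a question that goes back to Duvaut and Lions \cite{DL}.

This article answers that question in the negative. We consider the following problem: Find a displacement $u$, with boundary traction $r=(q,p)\in\RR^2\times\RR$, such that
\begin{subequations}\label{eq:problem}
\begin{align}
-\operatorname{div}(E\,\mathbb C\nabla^su)&=b&&\text{in }\Omega,\\
u&=g&&\text{on }\GD,\\
r&=0&&\text{on }\partial\Omega\setminus\overline{\GD\cup\GC},\\
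u_3\geqslant0,\quad p\geqslant0,\quad pu_3&=0&&\text{on }\GC,\\
|q|\leqslant fp,\quad q\cdot u_t+fp|u_t|&=0&&\text{on }\GC.
\end{align}
\end{subequations}
Here $\Omega\subset\RR^3$ is any bounded Lipschitz domain that agrees with $\RR^3_+=\{x_3>0\}$ near the origin, for instance a cube. The set $\GD\subset\partial\Omega$ is open and non-empty, with $0\notin\overline{\GD}$. The contact boundary $\GC$ is an open subset of a fixed small disc about the origin in the plane $\Pi=\{x_3=0\}$. We write $u_t=(u_1,u_2)$, and $\nabla^s$ for the symmetric gradient. The elasticity tensor $\mathbb C$ is constant, symmetric and positive definite. The function $E$ is a \emph{modulus}, that is, it is measurable and bounded above and below by positive constants. The data are $g\in\RR^3$ and $b\in L^2(\Omega)^3$.

Our result, Theorem~\ref{thm:main}, is that for every $f>0$ one can choose $\mathbb C$, $E$ and $\GC$ so that \eqref{eq:problem} has no finite energy solution for an open set of data. In the example, $E$ is piecewise constant with a contrast that depends on $f$, and $\GC$ is a countable union of annuli.

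Existence for small friction and regular data was proved by Ne\v cas, Jaru\v sek \& Haslinger \cite{NJH}, Jaru\v sek \cite{J} and Eck \& Jaru\v sek \cite{EJ}. Ballard \& Iurlano \cite{BI} removed the smallness condition for isotropic bodies in two dimensions, and treated anisotropic ones below a critical coefficient. They also gave an example of non-existence, for the simpler steady sliding problem with an anisotropic material and large friction. Earlier examples of non-existence, such as Klarbring's \cite{K}, concern finite-dimensional rate problems. Non-uniqueness for the static problem was shown by Hild \cite{H}. We know of no previous example of non-existence for the static problem with a clamped body.

We use two kinds of small inclusions. A \emph{cell} has two feet joined by a lever. Large groups of cells act as a rigid contact with friction coefficient at most $3f/4$. A \emph{sensor} has two square patches, one carrying cells and the other the next generation of sensors. It presses its cells on the foundation when the total force through it has a friction ratio close to $f$, and lifts them when this ratio is at most $3f/4$. A load on the limit set of the sensors would obey Coulomb's law. Every generation of cells would then take a fixed share of the load, which is impossible. So all the load is on cells. But then every sensor lifts its cells, and nothing supports the body.

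This last argument has the pattern of Yablo's paradox \cite{Y}. The inclusions have the critical size of Cioranescu \& Murat \cite{CM}. That arbitrary responses can be built from springs and stiff phases is due to Camar-Eddine \& Seppecher \cite{CS}, see also \cite{GMO}. Our main technical step is to make the error of such a construction tend to zero while the contrast stays bounded.

Section~\ref{sec:op} contains the weak formulation and the operators we need. The inclusions are built in Section~\ref{sec:real}, and contact on a cell is studied in Section~\ref{sec:cell}. In Section~\ref{sec:analysis}, we assemble the body and prove non-existence. Section~\ref{sec:bem} draws the consequence for boundary elements.

\section{Boundary operators}\label{sec:op}
Until the last step of the proof of Theorem~\ref{thm:main}, we take $f\leqslant1$ and let $\mathbb C$ be isotropic, with unit Young's modulus and any Poisson ratio $\nu\in(-1,\frac12)$. We write $x\lesssim y$ for $x\leqslant Cy$, and $x\eqsim y$ if also $y\lesssim x$. Let
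\[
a(u,v)=\int E\,\mathbb C\nabla^su:\nabla^sv .
\]
On $\Omega$, we use this form on $\mathbb V=\{v\in H^1(\Omega)^3:v|_{\GD}=0\}$. On $\RR^3_+$, we use it on the fields in $L^6$ with gradient in $L^2$. It is coercive in both cases by Korn's inequality.

\subsection{Weak solutions}
A \emph{force} is an $\RR^3$-valued measure $\phi$ of compact support in $\Pi$ whose total variation lies in $H^{-1/2}(\Pi)$. We set $\|\phi\|=\sup_v\ip\phi v/a(v,v)^{1/2}$. Forces do not charge sets of zero $H^{1/2}$-capacity. Outside such a set, every point is a Lebesgue point of a given $v\in H^{1/2}$, and $\ip\phi v$ is the integral of these values \cite[Chapters 6 and 7]{AH}. For a force $pe_3$ with $p\geqslant0$, testing with $|v|$ and with cut-off functions gives
\begin{equation}\label{eq:cap}
\|\phi\|\lesssim\|pe_3\|\ \text{ if }|\phi|\leqslant p,\qquad
p(\text{union of $m$ discs of radius }\ell)\lesssim(m\ell)^{1/2}\|pe_3\|.
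\end{equation}

A \emph{weak solution} of \eqref{eq:problem} consists of $u\in g+\mathbb V$ and a force $r=(q,p)$ supported in $\overline{\GC}$ such that $a(u,v)=(b,v)+\ip rv$ for all $v\in\mathbb V$, and
\begin{equation}\label{eq:contact}
u_3\geqslant0\text{ a.e.\ on }\GC,\qquad|q|\leqslant fp,\qquad
u_3=0\ \text{ and }\ \frac{dq}{dp}\cdot u_t=-f|u_t|\quad p\text{-a.e.}
\end{equation}
The reaction may be singular, and it may charge $\overline{\GC}\setminus\GC$.

This notion includes the solutions of the quasi-variational inequality of \cite{DL}. To state that inequality, put $R(v)=a(u,v)-(b,v)$, and let $\kappa$ be a cut-off function equal to $1$ near our fixed disc and $0$ near $\GD$. Call $v\in g+\mathbb V$ admissible if $v_3\geqslant0$ a.e.\ on $\GC$. One seeks an admissible $u$ with
\begin{equation}\label{eq:qvi}
R(v-u)+fR\big(\kappa(|v_t|-|u_t|)e_3\big)\geqslant0\qquad\text{for all admissible }v.
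\end{equation}

\begin{lemma}\label{lem:weak}
Every solution of \eqref{eq:qvi} is a weak solution. If $|g|\leqslant2$ and $\|b\|_{L^2}\leqslant1$, every weak solution satisfies $\|u\|_{H^1}+\|r\|+p(\Pi)\leqslant M$. The constant $M$ is independent of $\GC$ and depends on $E$ only through its bounds.
\end{lemma}
\begin{proof}
Taking $v=u+\psi e_3$ with $\psi\geqslant0$ on $\GC$ shows that the normal part of $R$ is a measure $p\geqslant0$ on $\overline{\GC}$. Tangential variations show that its tangential part is a measure with $|q|\leqslant fp$. The choices $v=u\pm\kappa|u_3|e_3$ and $v=u-\kappa(u_t,0)$ give the rest of \eqref{eq:contact}. For the bound, $\ip ru\leqslant0$ implies $a(u,u)\leqslant(b,u-g)-\ip r{\kappa g}$, while $\|r\|\lesssim a(u,u)^{1/2}+\|b\|_{L^2}$.
\end{proof}

\subsection{Green operators and small inclusions}
Let $\G:\mathbb V'\to\mathbb V$ be the solution operator of $a$, so that $u=g+\G(b+r)$. On boundary forces it gives the Neumann-to-Dirichlet operator. Near points of $\Pi$ around which $E=1$, its kernel $\G(x,y)$ differs by a smooth function from the Boussinesq--Cerruti tensor $\Phi(x-y)$. This tensor is homogeneous of degree $-1$. For $x\in\Pi$ and $F=(Q,P)$ with $|Q|\leqslant P$, it satisfies
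\begin{equation}\label{eq:bouss}
(\Phi(x)F)_3=\frac{1+\nu}{2\pi|x|}\Big(2(1-\nu)P+(1-2\nu)\frac{Q\cdot x_t}{|x|}\Big)\gtrsim|\Phi(x)F|.
\end{equation}

An \emph{inclusion} is a modulus on $\RR^3_+$ that equals $1$ for $|x|>1$. We denote its half-space Green operator by $\Gh$. To insert it with centre $x_i\in\Pi$ and size $\ell$ means to use its rescaled copy as the modulus in the closed half-ball $\Ball_i$ of radius $\ell$ about $x_i$. The half-space operator $\Gh_i$ of this copy has kernel $\ell^{-1}\Gh((x-x_i)/\ell,(y-x_i)/\ell)$.

\begin{lemma}[Insertion]\label{lem:insert}
Fix a modulus on $\Omega$, with Green operator $\G'$, that equals $1$ near a compact subset $S$ of our disc. Insert inclusions with uniform bounds at points $x_i\in S$ of mutual distance at least $d$, with size $\ell\lesssim d^2$. Let $\G''$ be the new Green operator.

Let $\phi$ be a force on $\Ball_i$ with $\|\phi\|\lesssim\ell^{-1/2}$, or a unit point force in $\Ball_i\cap\Pi$ at distance $\gtrsim\ell$ from the set where the modulus is not $1$. Let $m$ be its resultant. Let $b$ be bounded in $L^2$, and let $r$ be a force with $|r|$ bounded in $H^{-1/2}$. Assume that $r$ vanishes on $\{|x-x_i|<d/2\}\setminus\Ball_i$, and near the point force if there is one. Then, uniformly as $d\to0$,
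\[
\ip{b+r}{\G''\phi}=m\cdot\G'\big(b+r|_{\Pi\setminus\Ball_i}\big)(x_i)+\ip{r|_{\Ball_i}}{\Gh_i\phi}+o(1).
\]
\end{lemma}
\begin{proof}
Take $x_i=0$ and put $w=\Gh_i\phi-\Phi m$. If we cut $\Gh_i\phi$ off near $\Ball_i$, we obtain the displacement of the homogeneous half-space under a smooth load of resultant $m$ in $\{|x|\leqslant3\ell\}$. Taylor expansion of the Green tensor of that half-space \cite{Mi} gives $|w|+|x||\nabla w|\lesssim\ell|x|^{-2}$ for $|x|\geqslant4\ell$.

Let $\kappa$ be a cut-off function equal to $1$ for $|x|<d/4$ and $0$ for $|x|>d/2$, and put $z=\G'(\cdot,0)m+\kappa w$. For $|x|<d/4$ we have $z=\Gh_i\phi+\psi$, with $\psi$ bounded in $C^1$. The residual of $z$ in the equation for $\G''\phi$ has three parts. They come from $\nabla\kappa$, from $\psi$ in $\Ball_i$, and from $\G'(\cdot,0)m$ in the other inclusions. By the embedding $H^1\subset L^6$, their norms in $\mathbb V'$ are at most of order
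\[
\ell d^{-3/2},\qquad\ell^{3/2},\qquad\Big(\ell^3\sum_{j\ne i}|x_j|^{-4}\Big)^{1/2}\lesssim\ell^{3/2}d^{-2}.
\]
Hence $\G''\phi-z\to0$ in $H^1$. It remains to note that $\|\kappa w\|_{L^2}\lesssim\ell^{1/2}$, and that $|\ip{r|_{\Ball_i}}\psi|\lesssim\ell^{1/2}$ by \eqref{eq:cap}.
\end{proof}

\section{Inclusions with prescribed compliance}\label{sec:real}
\subsection{Linkages and sensors}
Let $\Rig$ be the space of infinitesimal rigid motions and $O$ a bounded connected Lipschitz domain. Let $\Sigma\subset\partial O$ contain disjoint, smooth, open patches $\Sigma_1,\dots,\Sigma_m$, called \emph{terminals}. Suppose that $v_\xi\in H^1(O)^3$ depends linearly on $\xi\in\Rig^m$ and equals $\xi_i$ on $\Sigma_i$. For bounded $\mu\geqslant0$, define
\[
S_\mu(\xi)=\inf\Big\{\int_O\mu\,\mathbb C\nabla^sv:\nabla^sv\ :\ v\in H^1(O)^3,\ v=v_\xi\text{ on }\Sigma\Big\}.
\]
A \emph{linkage} is a piecewise constant $\mu\geqslant0$ whose support meets $\partial O$ only in the terminals. By a partition of unity, $S_\mu$ is additive over linkages with disjoint supports. Moreover $S_{t+\mu}\downarrow S_\mu$ as $t\downarrow0$. The next lemma is a variant of the synthesis results in \cite{CS,GMO}.

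\begin{lemma}\label{lem:link}
Let $\mathcal Q_c^0$ be finitely many quadratic forms. Assume that each involves at most seven terminals, and is a positive definite form on their motions modulo a common rigid motion. Then for all such forms $\mathcal Q_c$ near $\mathcal Q_c^0$, there is a linkage with $S_\mu=\sum_c\mathcal Q_c$. It depends linearly on $(\mathcal Q_c)$ and has fixed support.
\end{lemma}
\begin{proof}
In suitable coordinates, a positive definite form is $\sum x_i^2+\sum_{i<j}(x_i+x_j)^2$. So $\mathcal Q^0_c$ has positive coefficients in a basis of squares, and this persists under small changes of the form and the basis. It therefore suffices to approximate finitely many squares $l^2$ by disjoint linkages. Here $l=\sum_{i=1}^kw_i(\xi_i)$ with $2\leqslant k\leqslant7$, $w_i\in\Rig'$ and $\sum w_i=0$. We may assume that any $k-1$ of the $w_i$ are independent, and that the force and moment of each $w_i$ are not orthogonal.

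We first use rigid bodies and springs. A spring between bodies with motions $\xi,\xi'$, along a line through $x\in O$ of direction $e$, has energy proportional to $(e\cdot(\xi-\xi')(x))^2$. Each $w_i$ is the sum of two forces along skew lines, one through any chosen $x\in O$ and one through a nearby point. The plane in $\Rig'$ spanned by these contains no force along a third line. Starting again from a point on neither line, we get a second plane, which meets the first in $\RR w_i$. Join one body to an intermediate body by the first pair of springs, and that body to a third by the second pair. Minimising over the intermediate motion leaves a positive multiple of $w_i(\xi-\xi')^2$. In this way join terminal $i$ to one central body, for each $i$. Then
\[
\min_{\xi\in\Rig}\sum_iw_i(\xi_i-\xi)^2=l^2/k.
\]

Now replace the springs by disjoint short rods in $O$ along their lines, of radius $t$ and modulus proportional to $t^{-2}$. Replace each body by a thickened tree joining the ends of its rods, and attached to its terminal if it has one. In three dimensions, all these trees can be chosen disjoint. As their modulus tends to infinity they become rigid, by Korn's inequality.

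The energy of a rod is at least that of its spring, since $\mathbb C\nabla^sv:\nabla^sv\geqslant(e\cdot\nabla v\,e)^2$. This bound is attained as $t\to0$. Indeed, the elongation is produced by uniform extension, with the lateral contraction cut off near the ends. The other five relative motions are produced by rotating the cross-sections gradually about points of the axis, with strain $O(t)$.
\end{proof}

\begin{lemma}[Sensors]\label{lem:sensor}
Let $H\in\RR^{6\times6}$ be symmetric positive definite, with $3\times3$ blocks $H_{\alpha\beta}$, $\alpha,\beta\in\{D,I\}$, and let $\eta>0$. There are disjoint congruent closed squares $D,I$ in the unit disc of $\Pi$ with the following property. For all large $\Lambda$, there is an inclusion, equal to $1$ near $D\cup I$, such that
\[
|\Gh(x,y)-\Phi(x-y)-\Lambda H_{\alpha\beta}|\leqslant\eta\Lambda/2\qquad\text{for }x\in\alpha,\ y\in\beta.
\]
\end{lemma}
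\begin{proof}
Let $O$ be the unit half-ball minus two small half-balls, and take the three hemispheres as terminals. Choose a positive definite stiffness for the motions of the small half-balls relative to the outer hemisphere, such that the compliance for forces at their centres is $H$. Approximate it closely by $S_{t+\mu}$ with $t>0$. Take the modulus $(t+\mu)/\Lambda$ in $O$ and $1$ elsewhere.

Let $y$ be near the centre of a small half-ball, and $\kappa$ a cut-off function supported in it and equal to $1$ near its centre. Then $\Gh(\cdot,y)m-\kappa\Phi(\cdot-y)m$ is the displacement under a bounded smooth load with the resultant and moment of $m\delta_y$. After division by $\Lambda$, it converges as $\Lambda\to\infty$ to the solution with rigid half-balls and fixed exterior. By elliptic regularity, the convergence is uniform for $x,y$ near the centres. We take for $D,I$ small squares about the centres.
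\end{proof}

\subsection{Cells}
In Lemma~\ref{lem:sensor}, the contrast is unbounded as $\eta\to0$. For the cells, we need a vanishing error at bounded contrast. A cell will have two \emph{feet} $A,B\subset\Pi$, with normalised area measures $\chi_A,\chi_B$. For $y=(F_A,F_B)\in\RR^6$, we write $\chi y=F_A\chi_A+F_B\chi_B$. We also regard a vector in $\RR^6$ as a displacement that is constant on each foot.

\begin{lemma}[Cells]\label{lem:cell}
Let $H\in\RR^{6\times6}$ be symmetric positive definite. There is $c_H>0$ and, for each depth $n\geqslant2$, an inclusion with bounds independent of $n$ and with feet $A,B$ in the unit disc, such that the following hold. The feet are made of finitely many open annuli with disjoint closures.
\begin{enumerate}
\item[(i)] For all forces $\phi$ on $\overline{A\cup B}$, we have $|\ip\phi{\Gh\chi y-c_HHy}|\lesssim2^{-n/2}|y|\,\|\phi\|$.
\item[(ii)] Let $(q',p')$ be a force on $\overline{A\cup B}$ such that $p'$ has zero mass on each foot. Let $\beta$ be $\RR^2$-valued and constant on each foot. Then $\|(\beta p',0)\|\leqslant C_0\max|\beta|\,\|(q',p')\|$, where $C_0$ depends only on $\nu$.
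\end{enumerate}
\end{lemma}
\begin{proof}
Rescaling lengths or the modulus only changes $c_H$. We may therefore assume that $H>2\,\mathrm{Id}$, work in a half-ball of radius $10$, and use an exterior modulus $\Lambda$ independent of $n$.

\emph{Step 1: geometry.} The cones $x_3=|x|/3$ and $x_3=2|x|/3$ divide the \emph{shell} $\{1<|x|<2,\ x_3>0\}$ into a lower block, a gasket and an upper block. Fix a large $N$ and put $\rho=2/N$. Choose $N$ points $z_c\in\Pi$ with mean zero, such that the discs of radius $3\rho$ about them are disjoint and lie in $\{|x|<1/2\}$.

A shell $s$ of level $k$ has a centre $x_s$ and scale $\rho^k$. Its children have centres $x_s+\rho^kz_c$ and level $k+1$. We start with two shells of level $0$, labelled $\alpha=A,B$ and centred at $\pm5e_1$. We stop at the shells of level $n$, called leaves. The foot $\alpha$ is the union of the bases of the leaves that descend from $\alpha$.

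The region between a shell and its children is its \emph{chamber}; for a leaf, this is the inner half-ball. The root chamber lies between the exterior $\{|x|>10\}$ and the first two shells. We take the modulus
\[
\Lambda\text{ in the blocks and the exterior},\qquad\Lambda^{-1}\text{ in the gaskets},\qquad\Lambda^{-2}+\mu\text{ in the chambers}.
\]
Here $\mu$ consists of linkages whose terminals are faces of the blocks and of the exterior.

\emph{Step 2: a discrete energy.} A \emph{state} $\zeta$ assigns rigid motions $\xi_s,\xi_s'$ to the lower and upper block of each shell, and zero to the exterior. At a shell $s$ of level $k$, we identify $\xi\in\Rig$ with $(\xi(x_s),\rho^k\operatorname{curl}\xi)\in\RR^6$, and we put $m_s=\xi'_s-\xi_s\in\RR^6$. Below, $c$ denotes a child of $s$, $k$ the level of $s$, and $\alpha$ its foot. The vectors
\[
\zeta_0=(\xi_A,m_A,\xi_B,m_B),\qquad\Delta_c=(\xi_c-\xi_s,\ m_c-m_s/2)
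\]
are free coordinates for states. Put $|\zeta|_s^2=\rho^k(|m_s|^2+\sum_c|\Delta_c|^2)$. In sums over $s$, we include the root chamber, with $k=0$ and $|\zeta|_s=|\zeta_0|$.

Let $\iota_\alpha$ embed $\RR^3$ as the $\alpha$ half of $\RR^6$, and define
\begin{gather*}
\omega_0=(\xi_A(x_A),\xi_B(x_B))-m_A-m_B,\qquad\omega_c=\iota_\alpha(\xi_c-\xi_s)(x_c)+m_s-m_c,\\
\En(\zeta)=\omega_0\cdot(H-2\,\mathrm{Id})^{-1}\omega_0+|m_A-m_B|^2+\sum_\alpha|\xi_\alpha-(Hm_A)_\alpha|^2+\sum_c\rho^k\Big(\frac2N|\omega_c|^2+|\Delta_c|^2\Big),
\end{gather*}
where $(Hm_A)_\alpha$ is read as a translation. The first three terms together are positive definite in $\zeta_0$. The term of $c$ is comparable to $\rho^k(|m_s|^2+|\Delta_c|^2)$.

For $y=(F_A,F_B)$, let $\zeta^y$ be the state with $\xi_s=(Hy)_\alpha$ and $m_s=2^{-k}y$. It has $\Delta_c=0$, $\omega_0=(H-2\,\mathrm{Id})y$ and $\omega_c=2^{-k-1}y$. The bilinear form of $\En$ therefore satisfies
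\begin{equation}\label{eq:telescope}
\En(\zeta^y,\zeta)=y\cdot\omega_0+\sum_cN^{-k-1}y\cdot\omega_c=N^{-n}\sum_{\text{leaves }s}\big(F_\alpha\cdot\xi_s(x_s)-y\cdot m_s\big).
\end{equation}
The sum telescopes because the $z_c$ have mean zero.

We introduce tuning matrices $\Theta_0=\Theta_0^T$ and $\Theta_c$, each of norm at most $\theta$, and set
\[
\En^\Theta(\zeta)=\En(\zeta)+\zeta_0\cdot\Theta_0\zeta_0+2\sum_c\rho^km_s\cdot\Theta_c\Delta_c.
\]
For a small $\theta$ independent of $n$, we have $\frac12\En\leqslant\En^\Theta\leqslant2\En$. The root terms involve five terminals, and the terms of each $c$ involve four. After decreasing $\theta$, Lemma~\ref{lem:link} gives linkages that realise $\En^\Theta$, chamber by chamber. Up to scaling, only three families of linkages are needed, so their bounds are independent of $n$ and $\Lambda$. The chambers of the leaves contain no linkage.

\emph{Step 3: decomposition of displacements.} From now on, $o(1)$ refers to $\Lambda\to\infty$ and is uniform in $n$ and $\Theta$. Let $L\zeta$ take the values $\zeta$ on the blocks and the exterior, interpolate in the polar angle in each gasket, and minimise the energy in each chamber. Then
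\begin{equation}\label{eq:LL}
|a(L\zeta,L\zeta')-\En^\Theta(\zeta,\zeta')|\leqslant o(1)\sum_s|\zeta|_s|\zeta'|_s.
\end{equation}

Given $v$, let $\zeta(v)$ consist of its $L^2$ projections onto $\Rig$ in the blocks. Take the restriction of $v-L\zeta(v)$ to each block and to the exterior. Extend it by a fixed bounded operator into the adjacent gasket and chambers, so that it vanishes elsewhere. Subtract these extensions, and take the restriction of the remainder to each gasket. It vanishes on the adjacent blocks. By reflection and cut-off, we extend it into the two adjacent chambers so that it vanishes on the linkages and on all other blocks and gaskets. Finally, replace each extension by the energy minimiser in the chambers. This gives
\[
v=L\zeta(v)+\sum_iw_i+v_0,
\]
where $i$ runs over the blocks, the gaskets and the exterior. The function $v_0$ vanishes outside the chambers and is $a$-orthogonal to the other terms.

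Let $|w_i|^2$ be the energy of $w_i$ within its own piece. By Korn's inequality and the choice of moduli, its energy elsewhere is $O(\Lambda^{-1})|w_i|^2$. Hence
\begin{equation}\label{eq:orth}
|a(w_i,w_j)|\lesssim\Lambda^{-1/2}|w_i||w_j|\quad(i\ne j),\qquad
|a(L\zeta,w_i)|\lesssim\Lambda^{-1/2}|w_i|\sum_{s\text{ adjacent to }i}|\zeta|_s.
\end{equation}
Moreover, $a(w_i,w_j)=0$ unless $i$ and $j$ border a common chamber, so each $i$ has a bounded number of neighbours. For large $\Lambda$, it follows that
\begin{equation}\label{eq:equiv}
a(v,v)\geqslant\tfrac14\Big(\En(\zeta(v))+\sum_i|w_i|^2\Big),\qquad a(L\zeta,L\zeta)\leqslant3\En(\zeta).
\end{equation}

\emph{Step 4: tuning.} Let $u_y$ minimise the energy subject to $\zeta(u_y)=\zeta^y$. Put $t=\rho^{1/2}/2$, so that $|\zeta^y|_s\lesssim t^k|y|$ and $Nt^2=1/2$. By \eqref{eq:orth}, the linear system for the components $w_i$ of $u_y$ is an $O(\Lambda^{-1/2})$ perturbation of the identity in the norm $\max_it^{-k(i)}|w_i|$. Here $k(i)$ is the level of $i$. A Neumann series gives
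\begin{equation}\label{eq:decay}
|w_i|\lesssim\Lambda^{-1/2}t^{k(i)}|y|.
\end{equation}
For every $v$, with $\zeta=\zeta(v)$, we therefore have
\[
a(u_y,v)=a(u_y,L\zeta)=\En^\Theta(\zeta^y,\zeta)+R(y,\zeta),\qquad|R(y,\zeta)|\leqslant o(1)|y|\sum_st^k|\zeta|_s.
\]

Suppose that $\Delta_c$ is the only non-zero coordinate of $\zeta$, and that the parent of $c$ has level $k$. Then $|\zeta|_s$ vanishes except at that parent, at $c$ and at the descendants of $c$. At level $k'$, it is $O(\rho^{k/2}t^{k'-k}|\Delta_c|)$. Since $Nt^2=1/2$, the last sum is $O(N^{-k}|\Delta_c|)$. The coordinate $\zeta_0$ is treated in the same way. Thus
\[
R(y,\zeta)=\zeta^y_0\cdot R_0\zeta_0+\sum_cN^{-k}y\cdot R_c\Delta_c,\qquad|R_0|+\max_c|R_c|=o(1).
\]
Here $R_0$ can be taken symmetric, because $R(y,\zeta^{y'})=a(u_y,u_{y'})-\En^\Theta(\zeta^y,\zeta^{y'})$ is symmetric in $y,y'$. We make it unique by requiring its quadratic form to vanish on a fixed complement of $\{\zeta_0^y:y\in\RR^6\}$.

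Fix $\Lambda$ large, independently of $n$. Then $\Theta\mapsto-(R_0,(R_c))$ is a continuous map of the set of tuning matrices into itself. By Brouwer's theorem it has a fixed point, and for this $\Theta$,
\begin{equation}\label{eq:exact}
a(u_y,v)=\En(\zeta^y,\zeta(v))\qquad\text{for all }y\text{ and }v.
\end{equation}

\emph{Step 5: conclusion.} The mean of $\xi_s$ over the base of $s$ is $\xi_s(x_s)$, and $(N\rho)^{-n}=2^{-n}$. So \eqref{eq:telescope}, \eqref{eq:equiv}, \eqref{eq:exact} and the Cauchy--Schwarz inequality give
\[
|a(u_y,v)-\ip{\chi y}v|\lesssim2^{-n/2}|y|\,a(v,v)^{1/2}.
\]
On the feet, $u_y-Hy$ is the sum of the $w_i$ of the lower blocks of the leaves. By \eqref{eq:decay}, this sum has energy $O(2^{-n}|y|^2)$. This proves (i).

For (ii), let $\max|\beta|=1$. Given $v$ with state $\zeta$, define $\tilde\zeta$ as follows. It vanishes at level $0$. On both blocks of any other shell $s$, it is the rigid motion that equals $\big(\beta\cdot(\xi_s-\xi_\alpha(x_\alpha))_t\big)e_3$ on $\Pi$. The root terms of $\En(\tilde\zeta)$ vanish. The others are controlled by the $\Delta_c$ and by the rotations of $\xi_A,\xi_B$. Hence $\En(\tilde\zeta)\leqslant C\En(\zeta)$ with an absolute constant.

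Add to $L\tilde\zeta$ local extensions of $(\beta\cdot w_{i,t})e_3$ from the lower blocks of the leaves, and call the result $\tilde v$. The modulus is at most $\Lambda$ everywhere. So Korn's inequality on the blocks and \eqref{eq:equiv} give $a(\tilde v,\tilde v)\leqslant C_0^2a(v,v)$, with $C_0=C_0(\nu)$. On each foot, $\tilde v=(\beta\cdot v_t-\text{const})e_3$. Therefore $\ip{(\beta p',0)}v=\ip{(q',p')}{\tilde v}$, which proves (ii).
\end{proof}

\section{Coulomb friction on a cell}\label{sec:cell}
From now on, let $f\leqslant f_0:=\min(1,1/(2C_0))$. Given $U\in\RR^3$, the \emph{nodal problem} is to find $y=(F_A,F_B)$, with $F_\alpha=(Q_\alpha,P_\alpha)$, such that $W=(U,U)+c_HHy$ satisfies
\begin{equation}\label{eq:nodal}
W_{\alpha,3}\geqslant0,\quad|Q_\alpha|\leqslant fP_\alpha,\quad P_\alpha W_{\alpha,3}=0,\quad Q_\alpha\cdot W_{\alpha,t}=-fP_\alpha|W_{\alpha,t}|\qquad(\alpha=A,B).
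\end{equation}
We first show that contact on a deep cell reduces to this problem. The comparison of $q$ with a multiple of $p$ is taken from Renard's uniqueness criterion \cite{R}.

\begin{lemma}\label{lem:reduce}
Let $(u_n,r_n)$ satisfy \eqref{eq:contact} on the feet of the cell of depth $n$, along a sequence $n\to\infty$. Assume that $U_n\to U$, and that $|\ip\phi{u_n-U_n-\Gh r_n}|\leqslant o(1)\|\phi\|$ for all forces $\phi$ on $\overline{A\cup B}$. Then the resultants $y_n\in\RR^6$ of $r_n$ on the two feet are bounded, and their limit points solve \eqref{eq:nodal}.
\end{lemma}
\begin{proof}
We drop the index $n$. Since $\ip ru\leqslant0$, both $\|r\|$ and $y$ are bounded. Put $r'=(q',p')=r-\chi y$ and $W=(U,U)+c_HHy$. By Lemma~\ref{lem:cell}(i),
\begin{equation}\label{eq:near}
|\ip\phi{u-W-\Gh r'}|\leqslant o(1)\|\phi\|.
\end{equation}
Let $\beta=Q_\alpha/P_\alpha$ on foot $\alpha$, or $\beta=0$ if $P_\alpha=0$. Then $|\beta|\leqslant f$, so \eqref{eq:contact} gives $\ip{p'}{u_3}\leqslant0$ and $\ip{q-\beta p}{u_t}\leqslant0$. The force $\phi=(q-\beta p,p')=r'-(\beta p',0)$ has zero resultant on each foot. By \eqref{eq:near} and Lemma~\ref{lem:cell}(ii),
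\[
0\geqslant\ip\phi u\geqslant(1-C_0f)\|r'\|^2-o(1)\|r'\|.
\]
Thus $\|r'\|\to0$. By \eqref{eq:near} and \eqref{eq:cap}, it follows that $\int|u-W|\,dp\to0$ and $\int(u_3-W_3)\,d\chi_\alpha\to0$. We can now pass from \eqref{eq:contact} to \eqref{eq:nodal}.
\end{proof}

We now choose the matrix of the cells. With $T_\alpha=-Q_\alpha/f$ and a parameter $L\geqslant1$, let
\begin{equation}\label{eq:Hcell}
y\cdot Hy=(P_A-P_B)^2+(P_A-T_A\cdot e_1)^2+|T_A|^2+L|T_B|^2.
\end{equation}

\begin{lemma}[Reduced friction]\label{lem:group}
There are $L,\delta_0,C>0$ with the following property. Let $U_3>0$ or $|U-e_1|\leqslant\delta_0$. For $i=1,\dots,m$, let $(Q^i,P^i)=F_A+F_B$ be the total force of a solution of the nodal problem for the cell rotated by $2\pi i/m$ about $e_3$. Then all these forces vanish if $U_3>0$, and in every case
\[
-U_3\leqslant CP^i,\qquad\sum_i|Q^i|\leqslant\tfrac34f\sum_iP^i+C.
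\]
The constants are independent of $m$.
\end{lemma}
\begin{proof}
The factor $c_H$ only rescales the forces, so we take $c_H=1$. We work in the frame of one cell, and let $\varphi\in[0,\pi]$ be the angle between $U_t$ and $e_1$. Put $\delta=-U_3$, $\sigma=P_A-T_A\cdot e_1\geqslant0$ and $Y=P_A-P_B$. Then
\begin{align*}
W_{A,3}&=-\delta+\sigma+Y,&fW_{A,t}&=fU_t+\sigma e_1-T_A,\\
W_{B,3}&=-\delta-Y,&fW_{B,t}&=fU_t-LT_B.
\end{align*}
Complementarity gives $\delta(P_A+P_B)=\sigma P_A+Y^2$. So the forces vanish if $\delta<0$. If $\delta=0$ and they do not vanish, then $P_A=P_B$ and $T_A=P_Ae_1$. The friction law then forces $\varphi=0$ and $P_A\leqslant f|U_t|$. This happens for at most one $i$, and the claims follow.

Let $0<\delta\leqslant\delta_0:=f/16$. From $W_{B,3}\geqslant0$ we get $P_B>0$, and so $Y=-\delta$. From $W_{A,3}\geqslant0$ we then get $P_A>0$, and so $\sigma=2\delta$. In particular $P_B=P_A+\delta\geqslant\delta$.

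Put $Z=fU_t+2\delta e_1$, and let $\varphi'$ be its angle with $e_1$. Then $|Z|\eqsim f$ and $\varphi'\eqsim\varphi$. The friction law on $A$ gives
\[
T_A=t\frac Z{|Z|},\qquad t=\min\Big(|Z|,\frac{2\delta}{1-\cos\varphi'}\Big),\qquad t\leqslant P_A=2\delta+t\cos\varphi'.
\]
Hence $P_B\eqsim\min(1,\delta/\varphi^2)$, with constants depending only on $f$. The friction law on $B$ gives $|T_B|\leqslant\min(P_B,2f/L)$. Comparing the sums over equally spaced angles with integrals, we obtain
\[
\sum_iP_B\geqslant c\,m\sqrt\delta-C,\qquad\sum_i|T_B|\leqslant Cm\sqrt{\delta/L}+C.
\]
For large $L$, therefore, $\sum|T_B|\leqslant\frac12\sum P_B+C$. Since $|T_A|\leqslant P_A\leqslant P_B$, the last claim follows.
\end{proof}

\section{Analysis}\label{sec:analysis}
In this section, we assemble the body and show that it has no equilibrium. The cells are those of \eqref{eq:Hcell}. To define the sensors, put
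\[
\eta=\tfrac1{100},\qquad\sig(F)=-Q\cdot e_1/f-\tfrac78P\quad\text{for }F=(Q,P).
\]
With $F=F_D+F_I$ and $X=F_I$, let $H^{\mathrm s}$ be the matrix of the form
\begin{equation}\label{eq:Hsensor}
(F_D,F_I)\mapsto M'|F|^2+(X_3-\sig(F))^2+|X_t|^2.
\end{equation}
Fix $M'$ so large that $(H^{\mathrm s}_{\alpha\beta}F)_3\geqslant2P$ for all $\alpha,\beta$ whenever $|Q|\leqslant fP$.

We apply Lemma~\ref{lem:sensor} to $H^{\mathrm s}$. Divide $D$ or $I$ into equal subsquares of side $d$, with centres $x_c$, and let $y\in\Pi$. The mean of $|\Phi(x_c-y)|$, with any term having $|x_c-y|<d/2$ replaced by zero, is bounded independently of $d$ and $y$. We fix $\Lambda$ so large that it is at most $\eta\Lambda/2$. By \eqref{eq:bouss}, there is a cone $\mathcal C=\{z:|z|\leqslant C_1z_3\}$ such that the kernel of the sensor satisfies
\begin{equation}\label{eq:cone}
\Gh(x,y)F\in\mathcal C\qquad\text{for }x\ne y\text{ in }D\cup I\text{ and }|Q|\leqslant fP.
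\end{equation}

\subsection{The body}
The construction has two small parameters $0<\tau\leqslant\gamma$. Generation $0$ is a single sensor of size $\ell_0$ at the origin, inserted in the modulus $1$. We put $\eps_0=\tau$.

Suppose that generation $j$ has $k_j$ sensors of size $\ell_j$. Divide each of their squares $D_i,I_i$ into $N_j$ equal subsquares, where $\sqrt{N_j}$ is a multiple of an integer $m_j$. At the centres of the subsquares, insert the \emph{children} of $i$, with size
\[
\ell_{j+1}=1/(\eps_jN_j).
\]
The children in $D_i$ are sensors. Those in $I_i$ are cells of depth $N_j$. We split each row of cells into \emph{groups} of $m_j$ consecutive cells, which we rotate as in Lemma~\ref{lem:group}. As $k_{j+1}\ell_{j+1}=k_j/\eps_j$ does not depend on $m_j$ and $N_j$, we may choose $\eps_{j+1}$ before them, such that
\begin{equation}\label{eq:eps}
\eps_{j+1}\leqslant\eps_j/2,\qquad\eps_{j+1}(1+k_{j+1}\ell_{j+1})\leqslant2^{-j}\tau\ell_0.
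\end{equation}

Let $E_j$ and $\G_j$ be the modulus and Green operator after generation $j$, with $E_{-1}=1$. Let $E=\lim E_j$, and let $\GC$ be the union of the feet of all cells. Every inclusion is inserted where the modulus is $1$, so the bounds of $E$ are those of a single sensor or cell. Let $K\subset\Pi$ be the set of points that lie in a sensor of every generation. Then $\overline{\GC}$ is contained in the union of $K$ and the closed feet.

We consider the non-empty open set of data given by
\begin{equation}\label{eq:data}
|g-(1,0,-\gamma)|+|(\G_{-1}b)(0)|<\gamma/2,\qquad\|b\|_{L^2}<1.
\end{equation}
Suppose that $(u,r)$ is a weak solution. For an inclusion $i$ of generation $j$, we define its total force and its ambient displacement by
\[
F_i=(Q_i,P_i)=r(\Ball_i),\qquad V_i=g+\G_{j-1}\big(b+r|_{\Pi\setminus\Ball_i}\big)(x_i).
\]
For a sensor, $X_i=r(I_i)$ is the force on its own cells. A cell $c$ of generation $j$ is \emph{idle} if $V_{c,3}>\eps_j$. Constants denoted by $C$ or implied by $O(\cdot)$ are independent of $j$, $\gamma$, $\tau$ and $\ell_0$.

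\begin{lemma}\label{lem:choice}
If $\gamma$ is small, then $\ell_0$, $m_j$ and $N_j$ can be chosen so that every weak solution with data \eqref{eq:data} has the following properties. Here $i$ is any sensor of generation $j$, and $c$ any of its children.
\begin{enumerate}
\item[(a)] We have $P_c\leqslant\eps_j\ell_j$, and
\[
\Big|V_c-V_i-\int_{\Ball_i\setminus\Ball_c}\Gh_i(x_c,y)\,dr(y)\Big|\leqslant\eps_j,\qquad
\Big|\mean_{D_i}\big(u-V_i-\Gh_i(r|_{\Ball_i})\big)\Big|\leqslant\eps_j.
\]
\item[(b)] For all descendants $c'$ of $i$ and $p$-a.e.\ $x\in K\cap\Ball_i$, the vectors $V_{c'}$ and $u(x)$ lie within $C\eps_j$ of $V_i+\mathcal C$. Moreover, $|u_t-e_1|\leqslant\frac1{10}$ holds $p$-a.e.\ on $K$.
\item[(c)] The idle cells of generation $j+1$ have total $p$-mass at most $\eps_{j+1}$, and
\[
\sum_{i\text{ of generation }j}\big(|X_{i,t}|/f-\tfrac34X_{i,3}\big)_+\leqslant\eps_{j+1},\qquad\mean_{c\text{ in }I_i}V_{c,3}\geqslant-C\eps_j.
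\]
\end{enumerate}
\end{lemma}
\begin{proof}
Each requirement will hold once $\ell_0$ is small or some $N_j$ is large, whatever is chosen later. We use the bound $M$ of Lemma~\ref{lem:weak} throughout.

\emph{Later generations.} For every force $\phi$,
\[
\ip\phi{u-g-\G_j(b+r)}=\int(E_j-E)\,\mathbb C\nabla^s\G_j\phi:\nabla^su.
\]
The integrand is supported in the half-balls of generation $j+1$, whose total volume tends to zero as $N_j\to\infty$. So the integral tends to zero when $\phi$ is a mean over one of the $D_i$. It also does so uniformly for $\phi$ on a cell of generation $j$ with $\|\phi\|\leqslant\ell_j^{-1/2}$. Indeed, $\nabla\G_j\phi$ is then uniformly bounded near the squares $D_i,I_i$, by elliptic regularity. When treating generation $j$, we may thus replace $\G$ by $\G_j$ with any prescribed error, at the price of a lower bound on $N_j$.

\emph{Proof of (a) and (b).} The bound on $P_c$ follows from \eqref{eq:cap} for large $N_j$. The spacing $d$ of generation $j\geqslant1$ satisfies $\ell_j=\text{const}\cdot d^2$ as $N_{j-1}\to\infty$. For $j=0$, take $d=\ell_0^{1/2}$. We apply Lemma~\ref{lem:insert} to a point force at $x_c$ and $r|_{\Pi\setminus\Ball_c}$, and then to the mean over $D_i$ and $r$. This gives the rest of (a).

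By \eqref{eq:cone}, the two terms involving $\Gh_i$ in (a) lie in $\mathcal C$. We sum along a chain of descendants. For $p$-a.e.\ $x\in K$, the means of $u$ over the squares $D_i$ containing $x$ tend to $u(x)$. This gives the first part of (b).

In particular, all the $V_c$ and these $u(x)$ lie within $C\gamma$ of $e_1+\mathcal C$. Any vector in this set with non-positive third component lies within $O(\gamma)$ of $e_1$. We fix $\gamma$ so that this distance is at most $\min(\delta_0,\frac1{10})$. As $u_3=0$ holds $p$-a.e., (b) follows.

\emph{Proof of (c).} Fix $m_j$ and let $N_j\to\infty$. Let $d$ be the spacing of the new cells. For a cell $c$ in $I_i$,
\[
V_c=v(x_c)+\int_{I_i\setminus\Ball_c}\Phi(x_c-y)\,dr(y)+o(1).
\]
Here $v$ belongs to a bounded equicontinuous family, because $E_j=1$ near $I_i$ and the remaining boundary forces stay away from $I_i$. Hence $\mean_c|V_c|\leqslant C_j$.

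Within the group of $c$, the integral varies by at most a constant, depending on $m_j$, times $\int d\,(d+|x_c-y|)^{-2}dp(y)$. The mean of this over $c$ is at most $C_jd|\log d|$. Given $R$, we may therefore discard a fraction $C_j/R+o(1)$ of the groups in each $I_i$, so that in the others $|V_c|\leqslant R$ and $V_c$ varies by $o(1)$. By \eqref{eq:cap}, the discarded cells have total $p$-mass at most $C_j'R^{-1/2}+o(1)$.

Rescale each remaining cell to unit size, which divides its force by $\ell_{j+1}$. By Lemma~\ref{lem:insert} and the first paragraph, it satisfies the hypotheses of Lemma~\ref{lem:reduce} with $U_n=V_c$. By compactness, the pairs $(V_c,F_c/\ell_{j+1})$ in each remaining group are within $o(1)$ of a common $U$ and of the total forces of nodal solutions. This is uniform over groups and solutions. By the choice of $\gamma$, Lemma~\ref{lem:group} applies to $U$.

Recall that $k_jN_j\ell_{j+1}=k_j/\eps_j$ is fixed. So the remaining idle cells have total mass $o(1)$, and the remaining groups contribute at most $Ck_j/(\eps_jm_j)+o(1)$ to the sum in (c). Since $V_{c,3}\geqslant-C$ also for the discarded cells,
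\[
-\mean_{c\text{ in }I_i}V_{c,3}\leqslant\frac{CM}{N_j\ell_{j+1}}+\frac{CC_j}R+o(1).
\]
The first term is $CM\eps_j$. We choose $m_j$ and $R$ large, and then $N_j$ large.
\end{proof}

Next, we determine what a sensor does. We call a square $D_i$ or $I_i$ \emph{active} if it carries some mass of $p$ outside the idle cells of all generations.

\begin{lemma}\label{lem:switch}
Every sensor $i$ of generation $j$ satisfies
\begin{align}
V_{i,3}&\geqslant-CP_i/\ell_j-C\eps_j,\label{eq:support}\\
X_{i,3}&\geqslant\sig(F_i)-3\eta P_i-C\eps_j\ell_j\qquad\text{if $D_i$ is active},\label{eq:on}\\
X_{i,3}&\leqslant\sig(F_i)+3\eta P_i+C\eps_j\ell_j\qquad\text{if $I_i$ is active}.\label{eq:off}
\end{align}
\end{lemma}
\begin{proof}
Put $\lambda=\Lambda/\ell_j$. For $\alpha\in\{D,I\}$, let $Z_\alpha=V_{i,3}+\lambda\big(H^{\mathrm s}_{\alpha D}r(D_i)+H^{\mathrm s}_{\alpha I}X_i\big)_3$. Differentiating \eqref{eq:Hsensor} with respect to $X_3$ at fixed $F$ gives
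\begin{equation}\label{eq:diff}
Z_I-Z_D=\lambda\big(X_{i,3}-\sig(F_i)\big).
\end{equation}
For the children $c$ in the square $\alpha$, Lemmas~\ref{lem:sensor} and~\ref{lem:choice}(a) give
\begin{equation}\label{eq:two}
V_{c,3}\geqslant Z_\alpha-\eta\lambda P_i-C\eps_j,\qquad\mean_cV_{c,3}\leqslant Z_\alpha+2\eta\lambda P_i+C\eps_j.
\end{equation}
The first inequality uses the sign in \eqref{eq:bouss}, and the second the choice of $\Lambda$.

We claim that
\begin{equation}\label{eq:lower}
Z_\alpha\geqslant-2\eta\lambda P_i-C\eps_j\qquad(\alpha=D,I).
\end{equation}
For $\alpha=I$, this follows from \eqref{eq:two} and Lemma~\ref{lem:choice}(c). Since $Z_I\leqslant V_{i,3}+C\lambda P_i$, it implies \eqref{eq:support} for every sensor. Averaging \eqref{eq:support} over the children in $D_i$ gives
\[
\mean_cV_{c,3}\geqslant-CM/(N_j\ell_{j+1})-C\eps_{j+1}\geqslant-C\eps_j.
\]
So \eqref{eq:lower} also holds for $\alpha=D$.

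An active square contains a cell that is not idle, or a part of $K$ of positive mass, on which $u_3=0$. By Lemma~\ref{lem:choice}(b), one of the children in this square has $V_{c,3}\leqslant C\eps_j$. Then $Z_\alpha\leqslant\eta\lambda P_i+C\eps_j$ by \eqref{eq:two}. Combining this with \eqref{eq:diff}, and with \eqref{eq:lower} for the other square, proves \eqref{eq:on} and \eqref{eq:off}.
\end{proof}

\begin{lemma}\label{lem:K}
The limit set carries no load: $p(K)=0$.
\end{lemma}
\begin{proof}
If $D_i$ is not active, then $\sig(F_i)\leqslant P_i$, and $P_i$ is $X_{i,3}$ plus the mass of the idle cells in $D_i$. Otherwise \eqref{eq:on} holds. Summing over the sensors of generation $j$, we get
\[
\sig\Big(\sum_iF_i\Big)-3\eta\sum_iP_i\leqslant\sum_iX_{i,3}+C\eps_j(1+k_j\ell_j).
\]
The squares $I_i$ of all generations are disjoint and $p$ is finite. By \eqref{eq:eps}, the right-hand side thus tends to zero as $j\to\infty$. Since $\sum_iF_i\to r(K)$, we obtain $\sig(r(K))\leqslant3\eta\,p(K)$.

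On the other hand, Coulomb's law and Lemma~\ref{lem:choice}(b) give $-q(K)\cdot e_1\geqslant\frac{15}{16}fp(K)$, so $\sig(r(K))\geqslant\frac1{16}p(K)$. As $3\eta<\frac1{16}$, the result follows.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm:main}
Let $\Omega$ and $\GD$ be as in the introduction, and let $f>0$. There are a constant elasticity tensor $\mathbb C$, a piecewise constant function $E$ with $0<\inf E\leqslant\sup E<\infty$, an open set $\GC\subset\partial\Omega\cap\Pi$, and a non-empty open cone of data $(g,b)\in\RR^3\times L^2(\Omega)^3$, for which \eqref{eq:problem} has no weak solution. In particular, \eqref{eq:qvi} has no solution.

If $\nu\in(-1,\frac12)$ and $f\leqslant f_0(\nu)$, then $\mathbb C$ may be taken isotropic with Poisson ratio $\nu$. For every $f$, it may be taken transversely isotropic.
\end{theorem}
\begin{proof}
Let first $f\leqslant f_0$, and suppose that the body above has a weak solution with data \eqref{eq:data}. For a sensor $i$, let $J_i$ be the sum of $(|X_{i',t}|/f-\frac34X_{i',3})_+$ over $i'=i$ and all sensors $i'$ descending from $i$. By Lemma~\ref{lem:K}, $F_i$ is the sum of the same $X_{i'}$. Therefore
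\[
\sig(F_i)\leqslant-\tfrac18P_i+J_i.
\]
If $I_i$ is active and $i$ is of generation $j$, then \eqref{eq:off} and $X_{i,3}\geqslant0$ yield
\[
P_i\leqslant C(J_i+\eps_j\ell_j).
\]
We sum this over those sensors with active $I_i$ that have no ancestor with the same property. These sensors are disjoint, and all the mass of $p$ outside them lies on idle cells. By Lemma~\ref{lem:choice}(c) and \eqref{eq:eps},
\[
p(\Pi)\leqslant C\sum_{j\geqslant1}\eps_j+C\sum_{j\geqslant0}\eps_jk_j\ell_j\leqslant C\tau\ell_0.
\]
The sensor of generation $0$ has $V_{i,3}\leqslant-\gamma/2$ by \eqref{eq:data}. So \eqref{eq:support} gives $\gamma\leqslant C\tau$. Since $C$ is independent of $\tau$, this is false if $\tau$ was chosen small enough. The problem is positively homogeneous, so there is no solution on the cone generated by \eqref{eq:data} either.

For $f>f_0$, let $S=\operatorname{diag}(1,1,f/f_0)$, and substitute $\tilde x=Sx$, $\tilde u(\tilde x)=S^{-1}u(x)$. Then $\nabla^s\tilde u=S^{-1}(\nabla^su)S^{-1}$, and the reaction $(q,p)$ becomes $(q,fp/f_0)$. Thus \eqref{eq:contact} with coefficient $f$ becomes \eqref{eq:contact} with coefficient $f_0$. We apply the first part in $S\Omega$ and pull back the energy form. The resulting tensor is $E$ times a constant, transversely isotropic, positive definite tensor.
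\end{proof}

\section{Boundary element approximations}\label{sec:bem}
We now show how the theorem affects a discretisation. Take the body and data of Theorem~\ref{thm:main}. Let $\mathcal T_h$ be finite triangulations of polygonal sets that exhaust $\GC$, with mesh size $h\to0$. Let $\mathcal K_h$ be the cone of piecewise constant tractions with $|q|\leqslant fp$. Following the formulation of de Saxc\'e and Feng \cite{DF}, we consider the method: Find $r_h\in\mathcal K_h$ such that $u_h=g+\G(b+r_h)$ satisfies
\begin{equation}\label{eq:bem}
\ip{\mu_h-r_h}{u_h+f|u_{h,t}|e_3}\geqslant0\qquad\text{for all }\mu_h\in\mathcal K_h.
\end{equation}

\begin{corollary}
Problem \eqref{eq:bem} has a solution for every $h$, and the $u_h$ are bounded in $H^1(\Omega)^3$. No sequence of solutions with $h\to0$ converges strongly in $H^1(\Omega)^3$.
\end{corollary}
\begin{proof}
The operator in \eqref{eq:bem} is continuous, and on $\mathcal K_h$ we have
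\[
\ip{r_h}{u_h+f|u_{h,t}|e_3}\geqslant\|r_h\|^2-C\|r_h\|.
\]
A finite-dimensional variational inequality with a continuous coercive operator has a solution \cite[Chapter I]{KS}. Taking $\mu_h=0$ and $\mu_h=2r_h$ shows that the left-hand side above vanishes, which gives the bound.

Suppose that $u_h\to u$ strongly. Then $r_h$ converges strongly to a force $r=(q,p)$ on $\overline{\GC}$, with $|q|\leqslant fp$ and
\[
\ip p{u_3}+\big(\ip q{u_t}+f\ip p{|u_t|}\big)=0.
\]
Also $\ip\mu{u+f|u_t|e_3}\geqslant0$ for all $\mu\in L^2(\GC)^3$ with $|\mu_t|\leqslant f\mu_3$, which gives $u_3\geqslant0$ a.e.\ on $\GC$. Hence $\ip p{(-u_3)_+}=\lim\ip{p_h}{(-u_3)_+}=0$. Both terms in the last display now have non-negative integrands, so these vanish. Thus $(u,r)$ is a weak solution, contrary to Theorem~\ref{thm:main}.
\end{proof}

Strong convergence fails in the same way for any Nitsche, penalty or mixed method whose strong limits are weak solutions.

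\section{Conclusions}
We have shown that bounded, uniformly positive elastic coefficients and a clamped boundary part do not guarantee an equilibrium with Coulomb friction, however small the friction coefficient is. The failure persists under small changes of the loads. Quasi-optimal estimates such as those of \cite{BFS} can therefore be extended to Coulomb friction only under further assumptions on the body or on $f$.

The example does not conflict with the existence theorems for small friction, whose thresholds depend on the material. It uses a discontinuous modulus, a contact boundary with infinitely many components, and three space dimensions. It does not decide whether existence can fail for a smooth anisotropic body with a regular contact boundary.

\end{document}
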